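\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\op}[1]{{\mathcal #1}}
\newcommand{\mat}[1]{{\mathbf #1}}
\newcommand{\pow}{\operatorname{pow}}
\newcommand{\Fill}{\operatorname{Fill}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Acute triangulations of arbitrary polyhedra]
{Acute triangulations of arbitrary polyhedra and strong discrete maximum principles in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that every polyhedron in $\R^3$ has a face-to-face triangulation in which all dihedral angles are acute. The result is uniform: any shape-regular tetrahedral mesh has a refinement, with a bounded number of tetrahedra per element, whose dihedral angles stay below $\pi/2$ by a fixed amount. For fine meshes the angles may be measured in the metric of any continuous diffusion tensor. On these refinements, linear finite elements for linear and semilinear elliptic equations satisfy the local and the global strong discrete maximum principle.
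\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Whether a finite element solution obeys a discrete maximum principle (DMP) depends on the angles of the mesh. Since the work of Ciarlet and Raviart~\cite{CR}, the standard hypothesis for equations with lower order terms has been that all dihedral angles are acute, uniformly in the mesh size. It appears, for example, in the treatment of reaction--diffusion equations~\cite{BKK}, nonlinear equations~\cite{KK}, and anisotropic equations~\cite{LHQ}; see also the survey~\cite{BJK}.

Dr\u{a}g\u{a}nescu and Scott~\cite{DS} derive a global \emph{strong} DMP from its validity on macroelements. Their examples with defective edges are planar. Their results on arbitrary subdomains and on semilinear equations (Theorems~4.2 and~6.1 there) apply in three dimensions as well, but require a strictly negative stiffness matrix entry for every edge with an interior endpoint. Acute meshes have this property. Weaker angle conditions for special tetrahedral configurations have been studied recently in~\cite{AAKS}. All these results leave open a basic question: does a given three-dimensional domain have an acute mesh at all?

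In the plane the answer has been known since Burago and Zalgaller~\cite{BZ}; see also~\cite{Sar,Bis}. In three dimensions, Eppstein, Sullivan and \"Ung\"or~\cite{ESU} found acute triangulations of the whole space and of a slab. The cube was triangulated, with the help of computers, by VanderZee, Hirani, Zharnitsky and Guoy~\cite{VHZG} and by Kopczy\'nski, Pak and Przytycki~\cite{KPP}, who also treated other Platonic solids. To our knowledge, the problem has remained open for general polyhedra, and even for a general tetrahedron; its history is told in~\cite{BKKS}. In dimensions four and higher not even the cube has an acute triangulation~\cite{KPP}.

This article solves the three-dimensional problem. We show that every polyhedron has an acute triangulation, and that the construction is uniform enough to give the strong DMP for anisotropic semilinear equations on any polyhedral domain. The basic building block is a layer of thin tetrahedra that join a coarse surface mesh to the boundary of a union of balls centered at its vertices. That boundary accepts any sufficiently fine, uniformly acute mesh that respects its creases. Such a layer can also nearly halve the turning angle at a corner. Repeating this step, we triangulate prisms over arbitrary triangles. Prisms then serve to connect two unrelated surface meshes, which allows us to sweep through a general domain.

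The only earlier result on acute triangulations that we use is the existence theorem for the cube. Several of the tools are classical. Power diagrams are described in~\cite{Aur}, and the sections of our layers are mixed complexes in the sense of~\cite{Ede}. Discs were used for nonobtuse planar meshing in~\cite{BMR}. The pattern of Section~\ref{ssec:pattern} is a thin version of the eight-triangle dissection of a square~\cite{CL}.

The main results are stated in Section~\ref{sec:problem}, and the layers are introduced in Section~\ref{sec:layers}. Section~\ref{sec:prisms} treats prisms and Section~\ref{sec:complexes} general domains. The application to elliptic equations is proved in Section~\ref{sec:elliptic}, and Section~\ref{sec:conclusion} contains closing remarks. A decomposition lemma is proved in Appendix~\ref{sec:appendix}.

\section{Problem formulation and main results}
\label{sec:problem}

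\subsection{Acute triangulations}
All triangulations and subdivisions are finite and face-to-face. A tetrahedron is \emph{acute} if its six dihedral angles are less than $\pi/2$. Equivalently, its barycentric coordinates satisfy
\begin{equation}
\label{eq:acute}
\nabla\lambda_i\cdot\nabla\lambda_j<0,\qquad i\ne j.
\end{equation}
A \emph{Euclidean $d$-complex} is a finite simplicial complex whose maximal simplices have dimension $d$ and carry Euclidean metrics that agree on common faces. A family of nondegenerate simplices is \emph{compact} if its vectors of edge lengths form a compact set.

\begin{theorem}
\label{thm:main}
For every compact family $\op{S}$ of tetrahedra and every integer $\nu$ there is a compact family $\op{A}$ of acute tetrahedra with the following property. If a Euclidean $3$-complex has all its tetrahedra in $\op{S}$, and at most $\nu$ of them at each vertex, then it has a subdivision with all tetrahedra in $\op{A}$.
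\end{theorem}

A polyhedron, by which we mean any finite union of tetrahedra, has some triangulation. This gives the following.

\begin{corollary}
\label{cor:main}
Every polyhedron in $\R^3$ has an acute triangulation.
\end{corollary}

\subsection{The model problem and its discretization}
Let the connected open set $D\subset\R^3$ be the interior of a polyhedron, and consider
\begin{equation}
\label{eq:pde}
-\operatorname{div}(a(x)\nabla u)+c(x,u)=f\quad\text{in } D
\end{equation}
with Dirichlet boundary conditions. The matrix $a$ is continuous, symmetric and positive definite on $\overline D$. The function $c$ is measurable in $x$, nondecreasing and $L_c$-Lipschitz in $u$, and $c(x,0)=0$. Let $\varphi_i$ be the piecewise linear nodal basis of a mesh of $D$. A \emph{discrete subdomain} $E$ is a union of elements. As in~\cite{DS}, it is \emph{connected} if the graph of its interior vertices is connected and each of its boundary vertices is adjacent to an interior one. A finite element solution with a nonnegative source satisfies
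\begin{equation}
\label{eq:super}
\int_E a\nabla u_h\cdot\nabla\varphi_i+\int_E c(\cdot,u_h)\varphi_i\ge0
\end{equation}
at all interior vertices of $E$. The \emph{strong DMP} holds on $E$ if every $u_h$ that satisfies~\eqref{eq:super}, and attains a nonpositive minimum over $E$ at an interior vertex, is constant on $E$. When $c\equiv0$ the word ``nonpositive'' is omitted. These are the properties sDMP-B and sDMP-A of~\cite{DS}.

We call a mesh \emph{$\Lambda$-regular} if, for any two elements that coincide or touch, the diameter of the first is at most $\Lambda$ times the inradius of the second. Graded meshes are allowed.

\begin{theorem}
\label{thm:dmp}
For every $\Lambda$ there are $N,\eps,h_0>0$ such that every $\Lambda$-regular mesh of $D$ with elements of diameter at most $h_0$ has a refinement with the following properties.

\textnormal{(i)} It is $N$-regular, and has at most $N$ tetrahedra in each original element.

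\textnormal{(ii)} The dihedral angles of each tetrahedron $T$, measured in the metric $a(x)^{-1}$ for any $x\in T$, are at most $\pi/2-\eps$.

\textnormal{(iii)} The strong DMP holds on every connected discrete subdomain, and $\overline D$ is such a subdomain.

If $a$ is constant, then \textnormal{(i)} and \textnormal{(ii)} require no restriction on the diameters.
\end{theorem}

\section{Layers of acute tetrahedra}
\label{sec:layers}

\subsection{Two elementary lemmas}

\begin{lemma}
\label{lma:tets}
\textnormal{(i)} Let the triangle $v_1v_2v_3$ have area $\Delta$. Let $p$ lie at distance $Y>0$ from its plane, above the point with barycentric coordinates $m_i$. Then $v_1v_2v_3p$ is acute if and only if all $m_i$ are positive and
\begin{equation}
\label{eq:pyramid}
(v_i-v_k)\cdot(v_j-v_k)>4\Delta^2m_im_j/Y^2,\qquad\{i,j,k\}=\{1,2,3\}.
\end{equation}
In particular, the faces of an acute tetrahedron are acute triangles.

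\textnormal{(ii)} Consider a circle of radius $\rho$ with axis $vv'$, whose center divides the segment $vv'$ into parts of lengths $d_1,d_2>0$. Let $p,q$ lie on it at angular distance $2\theta\in(0,\pi/2)$. If $d_1d_2<\rho^2\cos^2\theta$, then $vv'pq$ is acute.

\textnormal{(iii)} Let $pqr$ be a triangle with angles at most $\pi/2-\mu$, inscribed in a sphere with center $v$. If the ratio of its diameter to the radius is small enough, depending on $\mu>0$, then $vpqr$ is acute.
\end{lemma}

\begin{proof}
(i) Let $\mu_i$ be the barycentric coordinates in the plane. Then $\nabla\lambda_p=(0,1/Y)$ and $\nabla\lambda_i=(\nabla\mu_i,-m_i/Y)$. Since $4\Delta^2\,\nabla\mu_i\cdot\nabla\mu_j=-(v_i-v_k)\cdot(v_j-v_k)$, the claim follows from~\eqref{eq:acute}.

(ii) Take $v=(0,0,d_1)$, $v'=(0,0,-d_2)$, and $p,q=(\rho\cos\theta,\pm\rho\sin\theta,0)$. The four gradients are positive multiples of
\[
(\sin\theta,\pm\cos\theta,0),\qquad
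\Big(\frac{-1}{\rho\cos\theta},0,\frac{-1}{d_1}\Big),\qquad
\Big(\frac{-1}{\rho\cos\theta},0,\frac1{d_2}\Big),
\]
and their pairwise products are negative.

(iii) The point $v$ lies above the circumcenter, which is inside the triangle. If $d$ is the diameter of the triangle, the left side of~\eqref{eq:pyramid} is at least $d^2/C(\mu)$ and the right side is at most $d^4/Y^2$.
\end{proof}

A \emph{positive chain} is a finite sum of positively oriented tetrahedra. The next lemma spares us from checking that distant parts of a construction do not overlap.

\begin{lemma}
\label{lma:chain}
Suppose that the boundary of a positive chain consists of triangles in the facet planes of a convex polyhedron, and has winding number one inside the polyhedron and zero outside. Then the tetrahedra form a triangulation of the polyhedron.
\end{lemma}

\begin{proof}
The number of tetrahedra that contain a generic point is the winding number, so the tetrahedra tile the polyhedron. A face that meets the interior cancels in the boundary, and is therefore a whole face of a second tetrahedron. The tetrahedra containing a given point are connected through such faces containing that point. Hence the point lies in the same open simplex in all of them.
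\end{proof}

Acuteness is an open condition. Thus every compact family of acute tetrahedra has a \emph{tolerance} $\eps>0$: its members remain acute, with the same orientation, if their vertices are moved by at most $\eps$, or by an $\eps$-Lipschitz displacement.

\subsection{Meshes of curved regions}
A \emph{piece} is a compact connected oriented smooth manifold with corners, lying in $\R^3$ or in one simplex of a Euclidean $3$-complex. Its boundary is a union of pieces of lower dimension. We consider meshes that depend on a small parameter $h$.

\begin{definition}
\label{def:mesh}
An \emph{$h$-mesh} of a piece $S$ is a finite set of straight simplices of dimension $\dim S$, with vertices on $S$, such that
\begin{itemize}
\item[(a)] after division by $h$, they belong to a compact family independent of $h$;
\item[(b)] when they are oriented like $S$, the boundary of their sum is the sum of $h$-meshes of the boundary pieces;
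\item[(c)] their total measure is $1+O(h)$ times that of $S$.
\end{itemize}
A point is its own mesh. The mesh is \emph{acute} if the family in (a) consists of acute simplices. A mesh of a union of pieces consists of meshes that agree on common boundary pieces.
\end{definition}

By (a) the simplices are nearly tangent to $S$, so that (b) makes sense. The argument of Lemma~\ref{lma:chain} shows that a mesh of a surface projects locally onto a triangulation in the tangent plane. Meshes of adjacent pieces that agree on the common boundary form a mesh of the union.

\begin{definition}
A \emph{cylinder} is a union $M$ of three-dimensional pieces, together with a continuous function $F:M\to[0,1]$ that is smooth and has no critical point on each piece. Every boundary surface of a piece is required either to lie in one of the \emph{ends} $F^{-1}(0)$, $F^{-1}(1)$, or to be tangent to $\nabla F$. In the second case it is called a \emph{wall}.
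\end{definition}

\subsection{The join of a mesh with its dual}
Let $P$ be a triangulated surface with a weight $w_v$ at each vertex. The \emph{center} of an edge or triangle is the point of its affine hull at which the powers $|x-v|^2+w_v$ of its vertices agree. We call $P$ \emph{centered} if its triangles are acute and contain their centers in their interiors. The perpendiculars from the center of a triangle to its sides then end at the centers of the sides, and cut the triangle into three parts.

These perpendiculars form the \emph{dual diagram} $\widehat P$. It has a cell $\widehat\sigma$ for each simplex $\sigma$ of $P$. For a triangle this is its center; for an edge it is the union of the perpendiculars to that edge; for a vertex it is the union of the parts containing that vertex. The formula $\pow(x)=|x-v|^2+w_v$, $x\in\widehat v$, defines a continuous function.

Let $Q$ be a triangulation that subdivides $\widehat P$. The \emph{join} $P\star Q$ consists of the tetrahedra spanned by pairs
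\[
\sigma\in P,\qquad\tau\in Q,\qquad\tau\subset\widehat\sigma,\qquad\dim\sigma+\dim\tau=2.
\]
If $P$ is planar and $Q$ is lifted to a parallel plane, the join triangulates the layer between them. Indeed, its horizontal sections are the tilings by the sets $(1-t)\sigma+t\tau$. We always give the join the combinatorial orientation of this model.

To make the join acute, we choose a sphere $S_v$ about each vertex $v$ of $P$ and place the vertices of $Q$ so that
\begin{equation}
\label{eq:spheres}
\text{every vertex of $Q$ that belongs to $\widehat v$ lies on $S_v$.}
\end{equation}
The tetrahedra with $\dim\sigma=2,1,0$ are then of the three kinds in Lemma~\ref{lma:tets}.

\begin{lemma}
\label{lma:tall}
Let $P$ and $Q$ be acute $h$-meshes of a level set $\Sigma$ of a cylinder. Assume that $P$ has weights of size $O(h^2)$ for which the barycentric coordinates of the centers are bounded below by a positive constant. Assume that $Q$ subdivides $\widehat P$, up to errors $O(h^2)$ in the positions of its vertices. For every $\eps>0$ there is $H_0$ with the following property.

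Let $H:\Sigma\to[H_0,H_1]$ be Lipschitz, uniformly in $h$. Move each vertex of $Q$ by the distance $hH$ along its gradient line, all to the same side of $\Sigma$. If $h$ is small, then after a further displacement of these vertices by at most $\eps h$, which keeps them in their walls, $P\star Q$ is a positive chain of acute tetrahedra.

The number $H_0$ depends only on $\eps$, the shapes in $P$ and $Q$, and the bounds on the weights and centers. After division by $h$, the tetrahedra lie in a compact acute family that depends only on these data and $H_1$.
\end{lemma}

\begin{proof}
Suppose first that $\Sigma$ is planar, the walls are flat and perpendicular to it, $H$ is constant, and there are no errors. Scale so that $h=1$. Let $S_v$ have radius $(H^2-w_v)^{1/2}$, and put each vertex $x$ of $Q$ at height
\[
(H^2-\pow(x))^{1/2}=H+O(1/H).
\]
Then~\eqref{eq:spheres} holds. For large $H$ the chain is positive and the triangles of $Q$ are still uniformly acute. The centers of the simplices of $P$ are interior, and $Y$ and $\rho$ in Lemma~\ref{lma:tets} are close to $H$. So all three parts of that lemma apply.

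In general, let $S_v$ have radius $(h^2H(v)^2-w_v)^{1/2}$. Within distance $O(h)$ of any point, the configuration differs by $O(h^2)$ from a flat one. In the flat configuration, the spheres and walls on which a given vertex of $Q$ must lie meet transversally. By the implicit function theorem, \eqref{eq:spheres} can be achieved within $O(h^2)$ of the flat solution. If a vertex of $Q$ lies in a wall, then so do the centers of its spheres, so its correction can be chosen within that wall, once for all adjacent pieces. For small $h$ the errors are below the tolerance of the flat construction.
\end{proof}

\section{Acute triangulations of prisms}
\label{sec:prisms}

The central step in the proof of Theorem~\ref{thm:main} is the following special case.

\begin{theorem}
\label{thm:prism}
For every compact family of triangles there are $s>0$ and a compact family $\op{A}$ of acute tetrahedra with the following property. If a Euclidean $2$-complex $Z$ has its triangles in the given family, then $Z\times[0,s]$ has a triangulation with tetrahedra in $\op{A}$ that subdivides each prism $\tau\times[0,s]$, $\tau\in Z$.
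\end{theorem}

We prescribe a mesh on the vertical faces and fill each prism from the outside in.

\subsection{A pattern for vertical faces}
\label{ssec:pattern}
Fix $\delta\in(0,\pi/8]$ and put $\kappa=\frac12\tan\delta$. We use two further parameters: $\xi>0$ is small depending on $\delta$, and $\zeta>0$ is small depending on $\xi$.

Divide a line into intervals. Their endpoints are called $B$-points and their midpoints $A$-points. The interval with midpoint $A$ has half-length
\[
\ell=\tan\alpha_A,\qquad\delta\le\alpha_A\le\pi/2-\delta,
\]
so that $\kappa\ell\le1/2$. Cut the vertical plane over the line into rows of height $2\zeta$, and cut the rows into rectangles at the $A$-points. In one rectangle choose coordinates with $B$ at $0$ and the next $A$-point at $\ell$, and set
\[
A_0=(\ell,0),\quad A_2=(\ell,2\zeta),\quad B_0=(0,0),\quad B_2=(0,2\zeta),\quad B_\pm=(\pm\kappa\zeta^2,\zeta).
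\]
The rectangle is divided into eight triangles. They are
\[
t_1=A_0B_0B_+,\qquad t_2=A_0A_2B_+,\qquad t_3=B_0B_-B_+,
\]
the mirror images of $t_1$ and $t_3$ in the middle of the row, and the three analogous triangles to the left of $B$. We give the weight $w_A=\xi^2-(\ell-\xi)^2$ to the vertices over $A$, and the weight $0$ to all others. This weighted triangulation is \emph{the pattern}. The pattern \emph{of scale $h$} has lengths multiplied by $h$ and weights by $h^2$. It is transferred to the vertical surface over a curve by arclength.

\begin{lemma}
\label{lma:pattern}
The pattern is centered. A tetrahedron whose base is one of its triangles, and whose apex is at distance $Y\ge1/2$ above the center, is acute. The center of each edge divides it into parts with $d_1d_2<1/4$.
\end{lemma}

\begin{proof}
Equating powers, we find that the centers of $t_1,t_2,t_3$ are
\begin{equation}
\label{eq:centers}
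\big(\xi,\ \tfrac\zeta2-\kappa\xi\zeta+O(\zeta^3)\big),\qquad
\big(\xi+O(\zeta^2),\ \zeta\big),\qquad
\big(0,\ \tfrac\zeta2+O(\zeta^3)\big).
\end{equation}
They are interior, and their barycentric coordinates at $A_0$ and $A_2$ are at most $\xi/\ell$. We check~\eqref{eq:pyramid} at each vertex $v_k$.

In $t_1$ we have $4\Delta^2=\ell^2\zeta^2$. The left side is $\kappa\ell\zeta^2$ at $B_0$ and at least $\zeta^2/2$ at $B_+$; the right side is at most $4\ell\xi\zeta^2$ at both. In $t_2$ we have $4\Delta^2\le4\ell^2\zeta^2$. At $A_0$ and $A_2$ the left side is $2\zeta^2$ and the right side is at most $16\ell\xi\zeta^2$. At the remaining vertex of $t_1$ or $t_2$ the two sides are $\ell^2+O(\zeta^2)$ and $O(\zeta^2)$. In $t_3$ we have $4\Delta^2=4\kappa^2\zeta^6$, while the left side is $2\kappa^2\zeta^4$ at $B_\pm$ and $\zeta^2-\kappa^2\zeta^4$ at $B_0$. Thus~\eqref{eq:pyramid} holds in all cases. Finally, $d_1d_2\le\xi\ell+O(\zeta^2)$.
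\end{proof}

By~\eqref{eq:centers}, the dual cells of $A_0$, $B_0$ and $B_+$ are close to the \emph{bricks}
\begin{equation}
\label{eq:bricks}
[\xi,2\ell-\xi]\times[-\zeta,\zeta],\qquad
[-\xi,\xi]\times[-\tfrac\zeta2,\tfrac\zeta2],\qquad
[0,\xi]\times[\tfrac\zeta2,\tfrac{3\zeta}2].
\end{equation}
The other bricks are defined in the same way, and are truncated at the top and bottom of the pattern. The bricks form a cell complex isomorphic to the dual diagram. Its vertices are at least $\zeta/2$ apart, and differ from the corresponding centers by at most $\kappa\xi\zeta+O(\zeta^2)$. Hence the isomorphism is realized by a displacement whose size and Lipschitz constant are as small as we please.

\subsection{Filling a nearly smooth sleeve}
Let $\op{C}(\beta,\gamma)$ be the class of closed plane curves $\Gamma$, given in polar coordinates by a piecewise smooth function $r(\theta)$ with
\[
1/\beta\le r\le\beta,\qquad|r'|\le\beta,
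\]
and equipped with a finite set of \emph{marked points} that includes all corners. The interior angle at a marked point $A$ is required to be $\pi-\gamma_A$ with $0\le\gamma_A\le\gamma$. We call $\gamma_A$ the \emph{turning angle}, and put $\gamma_A=0$ at unmarked points.

An \emph{$\eps$-sleeve} over $\Gamma$ is a map $\Psi:\Gamma\times[0,s]\to\R^3$, with $s\le\eps$, that preserves the planes $z=0$ and $z=s$, and for which $\Psi-\id$ is bounded by $\eps$ and is $\eps$-Lipschitz. Let $Q$ be a triangulation of the intrinsically flat surface $\Gamma\times[0,s]$. We write $\Psi(Q)$ for the straight triangles spanned by the images of its vertices, oriented outward. We say that $\Psi(Q)$ \emph{can be filled} if it is, together with some triangles in the planes $z=0$ and $z=s$, the boundary of a positive chain of acute tetrahedra.

\begin{definition}
\label{def:fill}
Property $\Fill(\beta,\gamma)$ holds if there are $\mu,\eps>0$ such that the following is true. For every $\Gamma\in\op{C}(\beta,\gamma)$, every $\eps$-sleeve $\Psi$ over $\Gamma$, and every integer $m\ge1$, there are arbitrarily fine triangulations $Q$ of $\Gamma\times[0,s]$ such that
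\begin{itemize}
\item[(a)] the angles of $Q$ are at most $\pi/2-\mu$;
\item[(b)] the verticals over the marked points and the curves $z=ks/m$, $0\le k\le m$, consist of edges of $Q$;
\item[(c)] $\Psi(Q)$ can be filled.
\end{itemize}
\end{definition}

It is essential that $\mu$ and $\eps$ do not depend on the curvature of $\Gamma$ or on its number of corners.

\begin{lemma}
\label{lma:base}
For every $\beta$ there is $\gamma>0$ such that $\Fill(\beta,\gamma)$ holds.
\end{lemma}

\begin{proof}
{\bf Step 1: a smooth annulus.} Suppose that $\Gamma$ is smooth, and put $\rho=1/(2\beta)$. The curves $\Gamma_t$ with radial functions $\rho+t(r(\theta)-\rho)$, $0\le t\le1$, fill an annulus. Its product $M$ with $[0,s]$ is a cylinder with $F=t$, and $|\nabla F|$ lies between positive constants that depend only on $\beta$. We construct acute $h$-meshes of $M$ whose compact family depends only on $\beta$.

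The cube has an acute triangulation~\cite{KPP,VHZG}. By reflection we obtain an acute triangulation of the cubic grid; let $\eps_0$ be its tolerance. Take $\delta=\pi/8$, and choose $\xi,\zeta$ so that the displacement described after~\eqref{eq:bricks} has size and Lipschitz constant much smaller than $\eps_0$. Choose $\omega$ much smaller than $\eps_0\xi$, with $\zeta/(2\omega)$ an integer. Let $L$ be large, and let $h\to0$ through values for which $s/m$ is a multiple of $2\zeta h$. Consider the levels $t_k=k/(2n)$, $0\le k\le2n$, where $n=\lfloor1/(Lh)\rfloor$.

For odd $k$, put the pattern of scale $h$, with $1\le\ell\le2$, on $\Gamma_{t_k}\times[0,s]$. For even $k$, take the strip between $\Gamma_{t_k}$ and a parallel curve in the annulus at distance $\lceil1/\omega\rceil\omega h$. Fill its product with $[0,s]$ by a grid of cubes of side $\omega h$, with an even number of cubes along the curve. The cubes are distorted by a factor $1+O(h)$.

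Carry the bricks of each pattern along gradient lines to the facing sides of the two neighboring strips. Their horizontal edges lie on grid lines. Their vertical edges lie within $\omega h$ of grid lines, on verticals that are at least $\xi h/2$ apart. Hence a displacement within the side, of size much smaller than $\eps_0h$ and Lipschitz constant much smaller than $\eps_0$, makes the side subdivide the dual diagram. On $\Gamma\times[0,s]$, use such a displacement to bring grid lines to the marked points. Interpolate the displacements linearly across each strip. The strips remain acute.

For $L$ large, depending only on $\beta$, Lemma~\ref{lma:tall} now joins each pattern to the two neighboring strips and leaves the strips acute. The curvature of $\Gamma$ and the marked points affect only how small $h$ has to be.

{\bf Step 2: the general case.} Let $\Gamma\in\op{C}(\beta,\gamma)$. Mollifying $r$ gives a smooth curve $\Gamma^\circ$ with the same bounds, such that the radial map $\Gamma^\circ\to\Gamma$ is a displacement of size and Lipschitz constant at most $C\gamma$. Here $C$ depends only on $\beta$. Apply Step~1 to $\Gamma^\circ$, with the corresponding marked points.

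Move the outer boundary of $M$ by the radial map followed by $\Psi$. Move the inner boundary horizontally: its lower half onto the sphere of radius $\rho$ about $v=(0,0,0)$, and its upper half onto the sphere of radius $\rho$ about $v'=(0,0,s)$. Extend this displacement, coordinate by coordinate, to a $C(\gamma+\eps)$-Lipschitz displacement whose vertical component vanishes for $z=0$ and $z=s$. If $\gamma$ and $\eps$ are small in terms of $\beta$, the mesh remains acute.

Finally, join the triangles of the inner boundary to $v$ or $v'$, and join its edges at height $s/2$ to the edge $vv'$. For small $h$ these tetrahedra are acute by Lemma~\ref{lma:tets}(ii) and~(iii). The mesh on the outer boundary gives the required $Q$.
\end{proof}

\subsection{Halving the turning angles}
Let $\Gamma$ be a curve as above, with turning angles less than $\pi$. Divide it into intervals of half-lengths $h\tan\alpha_A$, so that every marked point is an $A$-point and
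\begin{equation}
\label{eq:alpha}
\gamma_A/2+\delta\le\alpha_A\le\pi/2-\delta.
\end{equation}
Draw a circle of radius $h$ about each $B$-point, and a circle of radius $h(1-w_A)^{1/2}$ about each $A$-point. Consecutive circles meet at a point on the inner side of $\Gamma$. If $\Gamma$ is straight between their centers, this point lies at distance $\xi h$ from $B$ along $\Gamma$, and at height $h(1-\xi^2)^{1/2}$. The arcs between consecutive intersection points form a new curve $\Gamma'$. We mark its corners and the midpoints of the arcs centered at $B$-points.

As $h\to0$ and then $\xi\to0$, the triangle formed by $A$, $B$ and the intersection point tends to a right triangle with angle $\pi/2-\alpha_A$ at $A$. Therefore $\Gamma'$ has the following properties in the limit.
\begin{itemize}
\item[(G1)] On the arc centered at $B$, its normal is the normal of $\Gamma$ at $B$.
\item[(G2)] The arc centered at $A$ subtends the angle $2\alpha_A-\gamma_A\ge2\delta$. Its normals are within $\alpha_A-\gamma_A/2$ of the bisector of $\Gamma$ at $A$.
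\item[(G3)] The turning angle at each end of that arc is $\alpha_A$.
\end{itemize}

\begin{lemma}
\label{lma:step}
Fix $\delta$ and assume $\Fill(\beta',\gamma')$. For every sufficiently small $\xi$ there are $\zeta,\eps>0$ with the following property. Let $\Gamma$ be divided as above, with $h$ small depending on $\Gamma$, and suppose that $\Gamma'\in\op{C}(\beta',\gamma')$. Let $\Psi$ be an $\eps$-sleeve over $\Gamma$ whose height $s$ is a multiple of $2\zeta h$, and let $P$ be the pattern of scale $h$ on $\Gamma\times[0,s]$. Then $\Psi(P)$ can be filled.
\end{lemma}

\begin{proof}
Let $\mu',\eps'$ be the constants in $\Fill(\beta',\gamma')$. We may assume that $\eps'$ is much smaller than $\mu'$. For a vertex $v$ of $P$, let $S_v$ be the sphere about $\Psi(v)$ whose radius is that of the corresponding circle. Divide $\Gamma'\times[0,s]$ into bricks $R_v$ as in~\eqref{eq:bricks}, with the arcs of $\Gamma'$ in place of the horizontal intervals. We claim that there is an $\eps'$-sleeve $\Psi'$ over $\Gamma'$ with
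\begin{equation}
\label{eq:newsleeve}
\Psi'(R_v)\subset S_v\quad\text{for all }v.
\end{equation}

Consider first the model case in which $\Psi=\id$ and $\Gamma$ is straight between consecutive $A$-points, and scale so that $h=1$. The three spheres of a triangle of $P$ meet above its center, on the inner side, at distance $1-O(\xi^2)$. By~\eqref{eq:centers}, this \emph{apex} differs from the corresponding vertex of the bricks by $O(\zeta^2)$ horizontally and by at most $\kappa\xi\zeta+O(\zeta^3)$ vertically.

The two spheres of an edge of $P$ meet in a circle that passes through the apexes of the adjacent triangles. For the edges $A_0A_2$, $B_0B_\pm$ and $B_2B_\pm$, its plane is horizontal up to an angle $O(\zeta)$, and the arc between the apexes follows an arc of $\Gamma'$. For all other edges, the arc between the apexes is vertical up to an angle $O(\zeta)$; for an edge in a plane $z=0$ or $z=s$ we stop the arc at that plane. Map each edge of the bricks to its arc, proportionally to length, and leave fixed the edges in these two planes. The resulting displacement has size and Lipschitz constant at most $C\xi+C(\xi)\zeta$ on the boundary of each brick.

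We fix $\xi$, and then $\zeta$, so that this bound is much smaller than $\eps'$. The model configurations around a brick form a compact set up to rigid motions, and in them the spheres meet transversally. So apexes and arcs depend continuously, in the $C^1$ sense, on the centers of the spheres. In the general case, the rescaled configuration around a brick differs from a translate of a model by $O(\eps)+O(h)$. Hence the displacement on the edges of the bricks still has size and Lipschitz constant much smaller than $\eps'$, provided that $\eps$ and $h$ are small.

Extend the displacement over each brick $R_v$ with a comparable Lipschitz constant, and project radially onto $S_v$. The projection changes nothing on the boundary of $R_v$. It adds a displacement with small Lipschitz constant, because $R_v$ is parallel to the nearby part of $S_v$ up to an angle $O(\zeta)$. This defines $\Psi'$. Distances along $\Gamma'$ and in the plane are comparable, with a constant depending on $\beta'$, so the local Lipschitz bounds give the global one. The claim is proved.

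Apply $\Fill(\beta',\gamma')$ to $\Psi'$ with $m=2s/(\zeta h)$. We obtain an arbitrarily fine triangulation $Q$ that subdivides the bricks, and a filling of $\Psi'(Q)$. The bricks are isomorphic to $\widehat P$, so we may form the join $\Psi(P)\star\Psi'(Q)$. By~\eqref{eq:newsleeve} it satisfies~\eqref{eq:spheres}. Its tetrahedra over the triangles of $P$ are acute by Lemma~\ref{lma:pattern} and continuity. Those over the edges and vertices are acute by Lemmas~\ref{lma:pattern} and~\ref{lma:tets}(ii),~(iii), once $Q$ is fine enough.

The join is a positive chain. Indeed, each apex lies on the inner side of its triangle. Each arc runs around its edge in the same sense as in a flat layer; for the edge $A_0A_2$ this is (G2), and for the others it holds because the adjacent triangles are coplanar and centered in the model. The triangles of $\Psi'(Q)$ keep their orientation because $\eps'$ is much smaller than $\mu'$. Adding the join to the filling of $\Psi'(Q)$ gives a filling of $\Psi(P)$.
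\end{proof}

\begin{lemma}
\label{lma:all}
Property $\Fill(\beta,\pi/2)$ holds for every $\beta$.
\end{lemma}

\begin{proof}
We show that, for $\gamma'\le\pi/2$,
\begin{equation}
\label{eq:double}
\Fill(\beta',\gamma')\ \Longrightarrow\ \Fill(\beta,\gamma)\qquad\text{whenever }\beta<\beta'\text{ and }\gamma<2\gamma'.
\end{equation}
Let $\Gamma\in\op{C}(\beta,\gamma)$. Take $\alpha_A=\gamma_A/2+\delta$ at the marked points. For small $h$, the rest of $\Gamma$ can be divided into intervals with $\delta\le\alpha_A\le2\delta$. By (G3), the turning angles of $\Gamma'$ are at most $\gamma/2+3\delta$. By (G1) and (G2), each normal of $\Gamma'$ is within $3\delta$ of a normal or bisector of $\Gamma$ at a point within distance $O(h)$. The bound on $r'$ says that these directions make an angle at most $\arctan(\beta/r)$ with the radius.

Consequently, if $\delta$ is small in terms of $\beta,\beta',\gamma,\gamma'$, then the polar angle increases along $\Gamma'$, and $\Gamma'\in\op{C}(\beta',\gamma')$. Apply Lemma~\ref{lma:step}, with $h\to0$ through values for which $s/m$ is a multiple of $2\zeta h$. The patterns satisfy (a)--(c) of Definition~\ref{def:fill}, with constants independent of $\Gamma$. This proves~\eqref{eq:double}.

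By Lemma~\ref{lma:base}, $\Fill(\beta+1,\gamma_0)$ holds for some $\gamma_0>0$. We may take $\gamma_0=(2/3)^n\pi/2$ for some $n\ge1$. Now use~\eqref{eq:double} $n$ times, each time decreasing the first argument by $1/n$ and multiplying the second by $3/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:prism}]
Let $8\delta$ be a lower bound for the angles of the triangles, and let $h$ be small. Make every vertex of $Z$ an $A$-point with $\alpha_A=\pi/2-\delta$. Divide the rest of each edge into equal intervals with $\delta\le\alpha_A\le2\delta$. Over each edge put one row of the pattern of scale $h$, so that $s=2\zeta h$. These meshes do not depend on the adjacent triangles.

Let $\Gamma$ be the boundary of a triangle $\tau$, with the origin at its incenter. Condition~\eqref{eq:alpha} holds. The normals of $\Gamma$ make angles at most $\pi/2-4\delta$ with the radius, and its bisectors are radial. By (G1)--(G3), for small $\xi$ and $h$ the normals of $\Gamma'$ make angles at most $\pi/2-\delta$ with the radius, and its turning angles are less than $\pi/2$. So $\Gamma'\in\op{C}(\beta',\pi/2)$, where $\beta'$ depends only on the family of triangles.

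Since $\Gamma$ is a polygon, we are in the model case of Lemma~\ref{lma:step}, and one choice of $\xi,\zeta,h$ serves for the whole family. Lemmas~\ref{lma:all}, \ref{lma:step} and~\ref{lma:chain} give an acute triangulation of $\tau\times[0,s]$ with the prescribed vertical faces.

The numbers of intervals on the three edges take finitely many values, and each choice is admissible on a compact set of triangles. On that set the prescribed vertices depend continuously on $\tau$, so a triangulation found for one $\tau$ can be perturbed to fit all nearby ones. A finite covering yields the compact family $\op{A}$.
\end{proof}

\section{Acute triangulations of complexes}
\label{sec:complexes}

In this section $X$ is a complex as in Theorem~\ref{thm:main}. The pieces used in a tetrahedron $\sigma$ of $X$ will depend only on $\sigma$, and smoothly so. Hence all constants, including the bounds on $h$, will depend only on $\op{S}$ and $\nu$.

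\subsection{Meshes of cylinders}

\begin{lemma}
\label{lma:cylinder}
For small $h$, a cylinder in $X$ has an acute $h$-mesh. If acute $h$-meshes are given on its ends, it has one that extends them.
\end{lemma}

\begin{proof}
{\bf Step 1: meshes of the level sets.} The pieces of the level sets form a compact family of surfaces with corners, so finitely many smooth triangulations serve for all of them. Uniform subdivision gives $h$-meshes of the pieces. To make them agree, choose on each boundary curve a grid whose spacing is a small fixed fraction of $h$. Move the boundary vertices to the nearest grid points, insert the remaining grid points, and cone the affected triangles from their middles.

The result is a Euclidean $2$-complex, to which we apply Theorem~\ref{thm:prism} after rescaling. The bottom of the triangulated product is an acute subdivision of it. Moving the new vertices by $O(h^2)$ onto their pieces, we obtain acute $h$-meshes of all level sets, with one compact family of triangles.

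{\bf Step 2: general position.} Choose equally spaced levels, including the ends, with spacing between $Lh$ and $2Lh$. Use the given meshes on the ends and those of Step~1 elsewhere. Let $P$ and $P'$ be the meshes on two consecutive levels, carried along gradient lines to the level $\Sigma$ halfway between them.

Acute triangles contain their circumcenters. So there is $c_0>0$ such that $P$ and $P'$ are uniformly centered for all weights in $[0,c_0h^2]$. Choose these weights independently and uniformly at random. A \emph{node} of a dual diagram is the center of a triangle, or of an edge on the boundary of a piece. Consider the event that a given node of one diagram lies within $c_1h$ of a given edge of the other diagram, in the same piece.

The line that carries the edge dual to $vv'$ is shifted by $(w_v-w_{v'})/(2|v-v'|)$ when the weights are introduced. So, for small $h$, the event has probability $O(c_1)$. Only nearby pairs need to be considered, and each event is independent of all but a bounded number of the others. The local lemma~\cite{EL} states that finitely many events of probability at most $p$, each independent of all but $n$ of the others, can be avoided simultaneously if $4pn\le1$. We may therefore fix $c_1>0$, independent of $L$ and $h$, and weights for which none of the events occurs.

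Locally the two diagrams are within $O(h^2)$ of planar diagrams with straight edges. The rescaled planar configurations with this separation property form a compact set. In each of them the edges cross transversally, away from the nodes, so the overlay is stable under perturbation. It follows that the barycentric subdivision of the overlay is an $h$-mesh $Z$ of $\Sigma$, with a compact family of triangles independent of $L$.

{\bf Step 3: filling the gap.} Apply Theorem~\ref{thm:prism} to $Z$. Place the resulting triangulation of $Z\times[0,sh]$ next to $\Sigma$, using gradient lines as verticals and keeping vertices in their walls. The errors are $O(h^2)$, so it remains acute, with a tolerance independent of $L$. Its bottom subdivides $\widehat P$ and its top subdivides $\widehat{P'}$. For large $L$, Lemma~\ref{lma:tall} joins the bottom to $P$ and the top to $P'$, without moving $P$ or $P'$. Doing this in every gap proves the lemma.
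\end{proof}

\subsection{The proof of the main theorem}
The complex cannot be swept by a single cylinder, but the exceptional regions can be made simple.

\begin{lemma}
\label{lma:decomposition}
There are a planar piece $U$ and numbers $\rho,C>0$ such that, for every small $\eta>0$, the complex $X$ is the union of the following sets, with disjoint interiors.

\textnormal{(i)} The balls of radius $\rho$ about the barycenters of all simplices. Each of them meets only simplices that contain its center.

\textnormal{(ii)} Disjoint tubes. In a tetrahedron of $X$, a tube is the image of $J\times\eta U$, where $J$ is a circle or an interval, under a smooth map whose differential is within $C\eta$ of an isometry. The ends lie in faces of $X$, and have the same parametrization by $\eta U$ in all adjacent tetrahedra.

\textnormal{(iii)} Three successive groups of cylinders. The cylinders in a group are disjoint. Those in the first group are disjoint from the tubes. Each of the others meets the union of the tubes and the earlier groups exactly in its two ends.
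\end{lemma}

The proof uses a Morse function whose gradient is tangent to all faces. It is deferred to Appendix~\ref{sec:appendix}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The piece $\eta U$ has $h$-meshes, for $h$ small compared with $\eta$, whose compact family does not depend on $\eta$. Apply Theorem~\ref{thm:prism} to such a mesh, and stack an even number of reflected copies of the result along each $J$. This stretches the copies by a factor $1+O(h)$, and gives the same mesh on all ends. The tolerance does not depend on $\eta$. We can therefore fix $\eta$ so small that we obtain acute $h$-meshes of the tubes.

Next apply Lemma~\ref{lma:cylinder} to the three groups of cylinders in turn. The meshes already present on their ends consist of faces of acute tetrahedra, and so are acute. We obtain an acute $h$-mesh of the complement of the balls. Join its triangles on each sphere to the center of that sphere. By Lemma~\ref{lma:tets}(iii), the new tetrahedra are acute for small $h$.

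Fix such an $h$. All tetrahedra now lie in a compact acute family that depends only on $\op{S}$ and $\nu$. By Lemma~\ref{lma:chain}, they triangulate each tetrahedron of $X$, and by construction these triangulations agree on common faces.
\end{proof}

\section{Application to linear and semilinear elliptic equations}
\label{sec:elliptic}

\begin{proof}[Proof of Theorem~\ref{thm:dmp}]
Let $\varrho$ be the piecewise linear function on the given mesh whose value at a vertex is the largest diameter of an element at that vertex. Take the barycentric subdivision of the mesh, followed by the edgewise subdivision of each tetrahedron into $n^3$ parts~\cite{EG}. Shapes and numbers of tetrahedra at a vertex stay bounded independently of $n$. Assign to an edge with vector $e$ and midpoint $y$ the length
\[
n\,(e\cdot a(y)^{-1}e)^{1/2}/\varrho(y).
\]
Let $x$ be any point of a small tetrahedron. Its assigned edge lengths agree with those in the constant metric $n^2\varrho(x)^{-2}a(x)^{-1}$, up to a relative error that tends to zero as $n\to\infty$ and $h_0\to0$. For constant $a$ the error is $O(1/n)$ regardless of $h_0$.

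For large $n$ and small $h_0$ we thus have a Euclidean $3$-complex to which Theorem~\ref{thm:main} applies, with $\op{S}$ and $\nu$ independent of $n$ and $h_0$. Transfer the acute subdivision to $D$ by barycentric coordinates. Fix $n$ and $h_0$ so that the error is well below the tolerance of $\op{A}$. This proves (i) and (ii).

Let $\mat{A}_{ij}=\int_Da\nabla\varphi_j\cdot\nabla\varphi_i$ and $\mat{M}_{ij}=\int_D\varphi_j\varphi_i$. By (i) and (ii), a tetrahedron of diameter $h_T$ with the edge $ij$ contributes at most $-h_T/C$ to $\mat{A}_{ij}$, and at most $h_T^3$ to $\mat{M}_{ij}$. After decreasing $h_0$ we have, for every edge,
\begin{equation}
\label{eq:strict}
\mat{A}_{ij}+L_c\mat{M}_{ij}<0.
\end{equation}

We conclude by the connectivity argument of~\cite{DS}. Let $u_h$ satisfy~\eqref{eq:super}, with nodal values $u_j$, and let it attain its minimum $m$ over $E$ at an interior vertex $i$. If $m\le0$ or $c\equiv0$, then $c(\cdot,u_h)\le L_c(u_h-m)$ on $E$. The rows of $\mat{A}$ sum to zero, so
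\[
0\le\sum_{j\ne i}(\mat{A}_{ij}+L_c\mat{M}_{ij})(u_j-m).
\]
By~\eqref{eq:strict}, $u_j=m$ at every neighbor of $i$. If $E$ is connected, it follows that $u_h\equiv m$ on $E$.

It remains to show that $\overline D$ is connected in the discrete sense. A simplex of a barycentric subdivision meets $\partial D$ in at most one closed face. Hence a simplex of the final mesh with all its vertices on $\partial D$ lies in $\partial D$. So every tetrahedron has an interior vertex, as does every face shared by two tetrahedra. Since $D$ is connected, any two tetrahedra are linked through such faces. This proves (iii).
\end{proof}

\section{Conclusions}
\label{sec:conclusion}

Together with the planar theorem~\cite{BZ} and the obstruction in~\cite{KPP}, Corollary~\ref{cor:main} shows that all polyhedra in $\R^d$ have acute triangulations if and only if $d\le3$. Theorem~\ref{thm:dmp} shows that the assumption of a uniformly acute family of meshes, common in the literature on DMPs, excludes no polyhedral domain and no continuous diffusion tensor in three dimensions. It can be met at the cost of a constant factor in the number of unknowns.

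The proof gives no useful value for this factor or for the gap between the angles and $\pi/2$, and it is not a practical meshing algorithm. Finding constructions with moderate constants remains open. Our results also do not cover anisotropic tensors that jump across interfaces.

\appendix
\section{The proof of Lemma~\ref{lma:decomposition}}
\label{sec:appendix}

We call a function on a part of $X$ \emph{tangential} if it is continuous, is smooth on each tetrahedron, and has its gradient parallel to each face at the points of that face. Smooth functions of tangential functions are tangential. Their gradients agree on common faces, and their gradient flows preserve all faces.

\subsection{A tangential Morse function}
Let $\tau$ be a face of dimension $j$ of a tetrahedron $\sigma$, with barycenter $b_\tau$. Write a point of $\sigma$ as $x_\tau+y_\tau$, where $x_\tau$ is its orthogonal projection onto the affine hull of $\tau$. Put $r=|x_\tau-b_\tau|$, and let $\Pi_\tau$ be the product of the barycentric coordinates of $x_\tau$ in $\tau$. Let $\chi(r)$ be a nonincreasing cutoff function with small support, equal to $1$ near $0$. The function
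\[
q_\tau=\chi r^2+(1-\chi)(2-\Pi_\tau)
\]
has positive radial derivative in the interior of $\tau$, except at $b_\tau$. Fix $\eps>0$ so that $\eps|q_\tau|\le1/8$ on all tetrahedra of $\op{S}$. For a small $\delta>0$ define
\[
g_\tau=j+\delta^{-2j-2}|y_\tau|^2-\eps q_\tau .
\]
On $\sigma$, let $g$ be the regularized minimum of these functions, as in~\cite[Lemma~I.5.18]{Dem}. That is, $g$ is the expectation of $\min_\tau(g_\tau+e_\tau)$, where the $e_\tau$ are independent with a smooth even density supported in $[-1/8,1/8]$. Call $\tau$ \emph{active} at a point if $g_\tau\le\min_{\tau'}g_{\tau'}+1/4$ there. Inactive faces can be omitted from the minimum, and $\nabla g$ is a convex combination of the gradients for active faces.

Let $\tau$ be active. Comparison with $g_\sigma$ gives $|y_\tau|\le C\delta^{j+1}$. If $j\ge1$, comparison with a facet $\tau'$ of $\tau$ gives $|y_{\tau'}|^2\ge\delta^{2j}/2$. Now $|y_\tau|$ is comparable to the sum of the barycentric coordinates $\lambda_v$ of $\sigma$ with $v\notin\tau$. Hence, for small $\delta$,
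\begin{equation}
\label{eq:active}
\lambda_v\ge\delta^j/C\quad(v\in\tau),\qquad\lambda_v\le C\delta^{j+1}\quad(v\notin\tau).
\end{equation}
At a point of a face, only subfaces of that face can therefore be active. So $g$ is well defined on $X$ and is tangential. It also follows from~\eqref{eq:active} that the active faces are nested, and that $x_\tau$ lies in the interior of $\tau$, with barycentric coordinates at least $\delta^j/C$.

If only $\tau$ is active, then $\nabla g=\nabla g_\tau$, which vanishes only at $b_\tau$. Suppose that several faces are active, and let $\tau$ be the smallest. We differentiate in the direction $y_\tau$. Comparison with a larger active face gives $\delta^{-2j-2}|y_\tau|^2\ge1/2$, so the derivative of $g_\tau$ is at least $1$.

Let $\tau'\supsetneq\tau$ be active. The derivative of $|y_{\tau'}|^2$ is $2|y_{\tau'}|^2\ge0$. The point $x_{\tau'}$ is close to $\tau$, so $\chi=0$ there. Its barycentric coordinates have logarithmic derivative $1$ at the vertices outside $\tau$, and $O(\delta)$ at the vertices of $\tau$. Thus $\Pi_{\tau'}$, and with it $g_{\tau'}$, has positive derivative. We conclude that $\nabla g\ne0$.

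Near $b_\tau$ only $\tau$ is active, by~\eqref{eq:active}. The critical points of $g$ are therefore exactly the barycenters, and near $b_\tau$
\begin{equation}
\label{eq:normalform}
g=j-\eps r^2+\delta^{-2j-2}|y_\tau|^2.
\end{equation}
The extrema of a tangential function on $X$ are critical points, so $0\le g\le3$.

\subsection{Neighborhoods of the critical levels}
Choose $\rho$ so that the balls of radius $3\rho$ about the barycenters are disjoint, meet only simplices containing their centers, and satisfy~\eqref{eq:normalform} with $|g-j|<1/4$. In such a ball write $r=R\cos\phi$ and $|y_\tau|=R\sin\phi$, with $0\le\phi\le\pi/2$. Put
\[
u=\log(R/\rho),\qquad v=\phi-\phi_j,\qquad\text{where }\tan^2\phi_j=\eps\delta^{2j+2}.
\]
Then $g-j$ has the sign of $v$. The function $u$ is tangential, and so is $v$ where $0<\phi<\pi/2$. Their gradients are orthogonal and have length $1/R$. The set $J=\{u=v=0\}$ is empty for $j=0,3$. In each tetrahedron containing $\tau$, it consists of two arcs if $j=1$, and of one circle if $j=2$. The directions of $x_\tau-b_\tau$ and $y_\tau$, together with $(u,v)$, are orthogonal product coordinates near $J$.

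Let $W_j$ be the part of $\{g=j\}$ outside the open balls of radius $\rho$. Near $W_j$ choose a tangential function $G$ that is a smooth positive multiple of $g-j$ and equals $v$ for $R\le2\rho$. To obtain it, interpolate between the factors $v/(g-j)$ and $1$ by a cutoff function of $R$. Lower bounds on $u$ are understood to hold automatically outside the balls of radius $3\rho$.

Let $K\subset[1,\infty)^2$ be a closed convex set with smooth boundary that agrees with $[1,\infty)^2$ outside $[1,2]^2$. Define the T-shaped region
\[
U_0=\{(u,v)\in[0,3]\times[-3,3]:\ (u,|v|)\notin\operatorname{int}K\}.
\]
The tubes are the sets $\{(u,v)\in\eta U_0\}$. They satisfy (ii) with $U=\rho U_0$. The first group of cylinders consists of the sets
\[
\{0\le u\le\eta,\ |v|\ge4\eta\}\qquad\text{and}\qquad\{|G|\le\eta,\ u\ge4\eta\},
\]
where $F$ is an affine function of $u$ and of $G$, respectively. The second group consists of the sets
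\[
\{0\le u\le\eta,\ 3\eta\le|v|\le4\eta\}\qquad\text{and}\qquad\{|v|\le\eta,\ 3\eta\le u\le4\eta\},
\]
where $F$ is an affine function of $|v|$ and of $u$, respectively. Each cylinder of the second group has one end on a tube and the other on a wall of the first group.

Let $N_j$ be the union of the balls of radius $\rho$, the tubes, and the cylinders that belong to the level $j$. For small $\eta$ it is a neighborhood of $\{g=j\}$ contained in $\{|g-j|<1/2\}$. Its boundary is smooth, and is locally a regular level set of a tangential function.

Consider the part of this boundary where $g>j$. For $R\le2\rho$ its outer normal is a nonnegative combination of $\partial_u$ and $\partial_v$, and the latter occurs only for $v\le2\eta$. By~\eqref{eq:normalform}, $g$ increases in these directions. Elsewhere the normal is $\nabla G$, and $\nabla G\cdot\nabla g>0$ near $W_j$. So $\nabla g$ points strictly out of $N_j$ on this part. In the same way it points strictly into $N_j$ where $g<j$.

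\subsection{The regions between critical levels}
For $j=0,1,2$, let $M_j$ be the closure of $\{j<g<j+1\}\setminus(N_j\cup N_{j+1})$. It contains no critical point of $g$. Each gradient line in it runs from $\partial N_j$ to $\partial N_{j+1}$ in bounded time, and meets both transversally. Let $T_-$ and $T_+$ be the times needed to reach these two surfaces from a given point. They are smooth on each tetrahedron.

They are also tangential. Indeed, along a face the normal derivatives of $g$ vanish, so the Hessian of $g$ preserves the space normal to the face. The linearized flow therefore preserves this space too. Thus the composition of a tangential function with the flow is tangential. Since the two surfaces are level sets of tangential functions, implicit differentiation shows that the normal derivatives of $T_\pm$ vanish.

The function $F=T_-/(T_-+T_+)$ is then tangential, and its derivative along $\nabla g$ is $1/(T_-+T_+)>0$. It makes $M_j$ a cylinder whose ends lie on $\partial N_j$ and $\partial N_{j+1}$, and whose walls lie in faces of $X$. The sets $M_0,M_1,M_2$ form the third group. \qed

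\begin{thebibliography}{99}

\bibitem{AAKS} S.~Ali, M.~Ashyraliyev, S.~Korotov, and S.~Silvestrov, \emph{Generalization of Strang-Fix remark for discrete maximum principles on tetrahedral meshes}, arXiv:2610.20403, 2026.

\bibitem{Aur} F.~Aurenhammer, \emph{Power diagrams: properties, algorithms and applications}, SIAM J. Comput. \textbf{16} (1987), 78--96.

\bibitem{BJK} G.~R. Barrenechea, V.~John, and P.~Knobloch, \emph{Finite element methods respecting the discrete maximum principle for convection-diffusion equations}, SIAM Rev. \textbf{66} (2024), 3--88.

\bibitem{BMR} M.~Bern, S.~Mitchell, and J.~Ruppert, \emph{Linear-size nonobtuse triangulation of polygons}, Discrete Comput. Geom. \textbf{14} (1995), 411--428.

\bibitem{Bis} C.~J. Bishop, \emph{Nonobtuse triangulations of PSLGs}, Discrete Comput. Geom. \textbf{56} (2016), 43--92.

\bibitem{BKK} J.~Brandts, S.~Korotov, and M.~K\v{r}\'{\i}\v{z}ek, \emph{The discrete maximum principle for linear simplicial finite element approximations of a reaction-diffusion problem}, Linear Algebra Appl. \textbf{429} (2008), 2344--2357.

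\bibitem{BKKS} J.~Brandts, S.~Korotov, M.~K\v{r}\'{\i}\v{z}ek, and J.~\v{S}olc, \emph{On nonobtuse simplicial partitions}, SIAM Rev. \textbf{51} (2009), 317--335.

\bibitem{BZ} Yu.~D. Burago and V.~A. Zalgaller, \emph{Polyhedral embedding of a net}, Vestnik Leningrad. Univ. \textbf{15} (1960), 66--80.

\bibitem{CL} C.~Cassidy and G.~Lord, \emph{A square acutely triangulated}, J. Recreational Math. \textbf{13} (1980/81), 263--268.

\bibitem{CR} P.~G. Ciarlet and P.-A. Raviart, \emph{Maximum principle and uniform convergence for the finite element method}, Comput. Methods Appl. Mech. Engrg. \textbf{2} (1973), 17--31.

\bibitem{Dem} J.-P. Demailly, \emph{Complex analytic and differential geometry}, Institut Fourier, Grenoble, 2012.

\bibitem{DS} A.~Dr\u{a}g\u{a}nescu and L.~R. Scott, \emph{Sufficient conditions for strong discrete maximum principles in finite element solutions of linear and semilinear elliptic equations}, arXiv:2509.00932, 2025.

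\bibitem{Ede} H.~Edelsbrunner, \emph{Deformable smooth surface design}, Discrete Comput. Geom. \textbf{21} (1999), 87--115.

\bibitem{EG} H.~Edelsbrunner and D.~R. Grayson, \emph{Edgewise subdivision of a simplex}, Discrete Comput. Geom. \textbf{24} (2000), 707--719.

\bibitem{ESU} D.~Eppstein, J.~M. Sullivan, and A.~\"Ung\"or, \emph{Tiling space and slabs with acute tetrahedra}, Comput. Geom. \textbf{27} (2004), 237--255.

\bibitem{EL} P.~Erd\H{o}s and L.~Lov\'asz, \emph{Problems and results on $3$-chromatic hypergraphs and some related questions}, Infinite and finite sets, vol.~II, North-Holland, 1975, pp.~609--627.

\bibitem{KK} J.~Kar\'atson and S.~Korotov, \emph{Discrete maximum principles for finite element solutions of nonlinear elliptic problems with mixed boundary conditions}, Numer. Math. \textbf{99} (2005), 669--698.

\bibitem{KPP} E.~Kopczy\'nski, I.~Pak, and P.~Przytycki, \emph{Acute triangulations of polyhedra and $\R^n$}, Combinatorica \textbf{32} (2012), 85--110.

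\bibitem{LHQ} C.~Lu, W.~Huang, and J.~Qiu, \emph{Maximum principle in linear finite element approximations of anisotropic diffusion-convection-reaction problems}, Numer. Math. \textbf{127} (2014), 515--537.

\bibitem{Sar} S.~Saraf, \emph{Acute and nonobtuse triangulations of polyhedral surfaces}, European J. Combin. \textbf{30} (2009), 833--840.

\bibitem{VHZG} E.~VanderZee, A.~N. Hirani, V.~Zharnitsky, and D.~Guoy, \emph{A dihedral acute triangulation of the cube}, Comput. Geom. \textbf{43} (2010), 445--452.

\end{thebibliography}

\end{document}
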